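\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Exotic compact quotients of the standard $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed 4-manifolds that are homeomorphic, pairwise nondiffeomorphic, and all covered by the standard $\R^4$. They have a common double cover, and their fundamental group is word hyperbolic.
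\end{abstract}

\maketitle

\section{Introduction}

The model examples for the Borel conjecture are tori and nonpositively curved locally symmetric spaces. These are quotients of Euclidean space. For such quotients, smooth rigidity is a question about group actions: is a smooth, free, proper, cocompact action on the standard $\R^n$ determined by the group? For $n\geq5$ the answer is no, and the failure is never visible in the universal cover, since $\R^n$ has only one smooth structure \cite{Sta}. It often disappears in a finite cover. For example, every fake PL $n$-torus with $n\geq 5$ is finitely covered by the standard one \cite[Chapter 15A]{Wal}.

In dimension four, the first exotic closed aspherical manifolds were found by Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}. Their work leaves the question about Euclidean space open. They conjecture that the universal covers of their examples are not even homeomorphic to $\R^4$, and they ask whether the two covers are diffeomorphic to each other \cite[Remark 4.3]{DHHRS}. We show that smooth rigidity fails for quotients of the standard $\R^4$, and that an infinite family of exotic structures can disappear in a double cover.

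\begin{theorem}\label{thm:main}
There is an infinite family of closed, orientable, smooth 4-manifolds that are pairwise homeomorphic and pairwise nondiffeomorphic, such that
\begin{enumerate}[label={\normalfont(\alph*)}]
\item the universal cover of each is diffeomorphic to the standard $\R^4$,
\item a single connected smooth manifold is a double cover of all of them, and
\item their fundamental group is word hyperbolic.
\end{enumerate}
\end{theorem}

In particular, some closed aspherical 4-manifold has infinitely many smooth free involutions that are conjugate by homeomorphisms but not by diffeomorphisms. In terms of actions on Euclidean space, we obtain the following.

\begin{corollary}\label{cor:actions}
There is a word hyperbolic group $\Gamma$ with infinitely many smooth, free, proper, cocompact actions on the standard $\R^4$ that are topologically conjugate and pairwise not smoothly conjugate, even up to automorphisms of $\Gamma$. All of these actions coincide on a subgroup of index two.
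\end{corollary}

Several recent papers concern exotic phenomena on aspherical 4-manifolds. Baykur \cite{Bay} produced nonorientable aspherical 4-manifolds with arbitrarily large finite collections of smooth structures. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM} produced exotic diffeomorphisms of aspherical 4-manifolds, which stay exotic in every cover. Assuming the exotic 4-spheres announced in \cite{OAI}, the note \cite{Con} obtains exotic structures on $T^4$, on hyperbolic 4-manifolds and on products of surfaces by connected sum. The universal covers that arise there are exotic $\R^4$'s. We use none of these results. As far as we know, no exotic pair of closed aspherical 4-manifolds was previously known to satisfy either (a) or (b). Outside the aspherical setting, exotic 4-manifolds with standard finite covers have a long history; see for instance \cite{FS81,Ue}.

As in \cite{DHHRS}, we first build compact aspherical manifolds $X_n$ with boundary and then close them up by Davis' reflection group trick \cite{Dav}. The difficulty is that the operation relating the $X_n$ has to change gauge-theoretic invariants, and yet has to become trivial in a cover. We start from the thickened knot exterior $N$ inside Gompf's infinite order cork \cite{Gom}. Twisting $N$ has no effect once a meridian of the knot bounds a $0$-framed smooth disk outside $N$. In place of such a disk we attach a Casson tower followed by capped surfaces. A capped surface has two families of caps, and either family alone is enough to compress it to a disk. Each of our caps meets itself, so neither family can be used in $X_n$. In a double cover, one sheet can use the first family and the other sheet can use the second, and the twists become trivial. The same redundancy shows that the universal cover is a union of balls.

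Capped surfaces come from the work of Freedman and Quinn \cite{FQ}, and the idea that their neighborhoods simplify in a covering space with free deck group goes back to Freedman \cite{Fre86}. The two families of cocores form Bing doubles of disks. Bing doubling was used to produce Brunnian exotic surface links in \cite{HKKMPS}.

The manifolds $X_n$ are constructed in \S\ref{sec:input}, and the closed manifolds $Q_n$ and their covers in \S\ref{sec:reflection}. We distinguish the $Q_n$ in two steps. In \S\ref{sec:exotic} we show that the natural homeomorphisms between them are not homotopic to diffeomorphisms. This adapts the covering argument of \cite{DHHRS}, with their genus bound replaced by a divisibility property of Seiberg--Witten invariants. In \S\ref{sec:aut} we show that the fundamental group is hyperbolic and has finite outer automorphism group, which takes care of the other homotopy classes.

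We do not produce nonpositively curved metrics on these manifolds. In particular, we do not decide whether $T^4$ or a closed hyperbolic 4-manifold has an exotic smooth structure with standard universal cover.

\section{The input manifolds}\label{sec:input}

Manifolds and embeddings are smooth unless we say otherwise, and corners are smoothed without comment. We regard the Seiberg--Witten invariant of a closed, simply connected 4-manifold $M$ with $b^+(M)>1$ as a function $\SW_M$ on characteristic classes $K\in H_2(M)$. The rest of the paper uses only the following properties of the input manifolds.

\begin{proposition}\label{prop:input}
There are compact, connected, oriented 4-manifolds $X_n$ for $n\geq0$, with a common boundary $Y$, and there is a class $\alpha\in H_2(Y)$, such that the following hold.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $X_0$ is built from handles of index at most two, and is homotopy equivalent to the wedge of a closed genus two surface and finitely many circles. The identity of $Y$ extends to a homeomorphism $X_0\to X_n$.
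\item Every compact subset of the universal cover $\widetilde X_0$ lies in a submanifold diffeomorphic to $B^4$.
\item There is a connected double cover $\widehat X_0\to X_0$ such that the corresponding double covers $\widehat X_n\to X_n$ are all diffeomorphic to $\widehat X_0$ relative to the boundary.
\item $X_n$ embeds in a homotopy 4-sphere.
\item $X_n$ embeds in a closed, simply connected 4-manifold $S_n$ with $b^+(S_n)=3$ that has a class $K$ with $K\cdot\alpha=4$ and $\SW_{S_n}(K)=\pm n$.
\item If $X_n$ is embedded in any closed, simply connected 4-manifold $M$ with $b^+(M)>1$, then $\SW_M(K)\in n\Z$ for every characteristic class $K$ with $K\cdot\alpha=4$.
\end{enumerate}
\end{proposition}

We describe the two ingredients, assemble them, and then prove the proposition.

\subsection{Twisting a thickened knot exterior}\label{subsec:twist}

Let $E$ be the exterior of the figure-eight knot, and let $N=[0,1]\times E$. Let $\eta\subset\partial N$ be a meridian in the torus $\{1/3\}\times\partial E$. Its \emph{$0$-framing} is the one induced by that torus. Since $\partial N$ is the double of $E$, the curve $\eta$ generates $H_1(\partial N)\cong\Z$ and normally generates $\pi_1(\partial N)$. The map $\pi_1(\partial N)\to\pi_1(N)$ is onto.

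Push the torus $\{2/3\}\times\partial E$ into the interior of $N$ to get a torus $\Lambda$. Let $N_n$ be the result of $1/n$-surgery on $\Lambda$ along the longitude of the knot, so that $N_0=N$ and $\partial N_n=\partial N$. For any 4-manifold $Z$ containing $N$, we write $Z_n$ for the result of replacing $N$ by $N_n$.

Surgery on a boundary-parallel torus amounts to regluing by a torus twist. That is, there is a diffeomorphism $N_n\to N$ whose restriction to the boundary is an $n$-fold twist along $\{2/3\}\times\partial E$ in the longitudinal direction \cite{Gom}.

\begin{lemma}\label{lem:ball}
Let $h$ be a 2-handle attached along $\eta$ with the $0$-framing. Then $N_n\cup h$ is diffeomorphic to $B^4$ for every $n$, and there is a diffeomorphism $N\cup h\to N_n\cup h$ that is the identity near the boundary.
\end{lemma}

\begin{proof}
Attaching a 3-dimensional 2-handle to $E$ along a meridian gives $B^3$, so $N\cup h=[0,1]\times B^3$. The torus twist is the identity near $\eta$, so $N_n\cup h\cong N\cup h$. The last assertion holds because every diffeomorphism of $S^3$ extends over $B^4$ \cite{Cer}.
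\end{proof}

With framing $-1$ in place of $0$, the union of $N$ and a 2-handle is Gompf's cork $C(1,1;-1)$. We need the following output of his construction.

\begin{theorem}[Gompf \cite{Gom}]\label{thm:gompf}
There is an embedding of $N$ in the elliptic K3 surface such that $\eta$ bounds a disk in the complement of $\inter N$ and $\Lambda$ lies in a neighborhood of a regular fiber. Replacing $N$ by $N_n$ performs knot surgery along that fiber, using a twist knot whose Alexander polynomial has the form $\pm n(t+t^{-1})+\mathrm{const}$.
\end{theorem}

Let $\phi$ be the class of the fiber. The knot surgery formula \cite{FS98} gives
\begin{equation}\label{eq:k3}
\SW_{K3_n}(2\phi)=\pm n.
\end{equation}
Here and below, second homology groups before and after the surgery are identified using cycles disjoint from the nullhomologous torus $\Lambda$.

\subsection{Capped surfaces}\label{subsec:capped}

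Let $F$ be a compact, connected, oriented surface of genus $g\geq1$ with one boundary circle. Choose disjoint simple closed curves $u_1,\dots,u_g$ and disjoint simple closed curves $v_1,\dots,v_g$ such that $u_i$ meets $v_j$ transversely in $\delta_{ij}$ points. Attach 3-dimensional 2-handles to $F\times[0,1]$ along the curves $u_i\times\{1\}$ and $v_i\times\{0\}$, and take the product with an interval. Call the result $H(F)$. It consists of $F\times D^2$ and $2g$ four-dimensional 2-handles, which we call the \emph{$u$-caps} and the \emph{$v$-caps}. Its \emph{attaching region} is $\partial F\times D^2$.

\begin{lemma}\label{lem:caps}
Relative to its attaching region, $H(F)$ is a standard 2-handle. If we omit some caps, all of the same type, what remains is a standard 2-handle with one 1-handle attached for each omitted cap. The attaching circle of an omitted cap runs geometrically once over the corresponding 1-handle.
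\end{lemma}

\begin{proof}
By symmetry we may suppose that no $u$-cap is omitted. The union of $F\times[0,1]$ with the 2-handles along the $u_i$ is a compression body. It is obtained from $D^2\times[0,1]$ by attaching $g$ 1-handles with belt circles $u_i\times\{0\}$. The 2-handle along $v_i$ cancels the $i$th of these and misses the other belt circles. Now take the product with an interval.
\end{proof}

A \emph{plumbed handle} is a manifold obtained from some $H(F)$ by plumbing each cap to itself one or more times, with arbitrary signs. Distinct caps are not plumbed to each other, and $F\times D^2$ is not involved in any plumbing.

We will find plumbed handles inside Casson handles, so we recall the relevant facts; see \cite{Cas,Fre82,GS}. A Casson handle is a union of finite towers, with the boundary removed except for the attaching region. The top stage of a finite tower carries framed circles, its \emph{tips}, to which the rest of the Casson handle is attached as a disjoint union of Casson handles. Attaching standard 2-handles to the tips turns a finite tower into a standard 2-handle. We also use the following two theorems.
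\begin{itemize}[leftmargin=2em]
\item (Casson \cite{Cas}; see \cite[Theorem 3.1]{Fre82}.) Let $d$ be a properly immersed disk in a simply connected 4-manifold $Z$. Suppose that some $\beta\in H_2(Z)$ has even square and $\beta\cdot d=1$. Then $Z$ contains a Casson handle attached along $\partial d$, with the framing for which $d\cdot d=0$.
\item (Freedman \cite[Theorem 1.1]{Fre82}.) Every Casson handle is homeomorphic to $D^2\times\R^2$ relative to its attaching region.
\end{itemize}

\begin{lemma}\label{lem:plumbed}
After finitely many blowups, any Casson handle $CH$ contains a plumbed handle with the same framed attaching circle.
\end{lemma}

\begin{proof}
Resolving the double points of the first stage core gives a compact, connected, oriented surface $F\subset CH$ bounded by the attaching circle. Since $CH$ is homeomorphic to $D^2\times\R^2$, the group $\pi_1(CH\setminus F)$ is finitely generated and is generated by meridians. So finitely many oriented meridians generate it. Adding an orientable tube to $F$ along a suitable arc has the effect of identifying any two given oriented meridians \cite{Boy}; see also \cite{BS}. After adding finitely many tubes, we may therefore assume that $F$ has positive genus and that $\pi_1(CH\setminus F)$ is cyclic, generated by a meridian.

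Choose a tubular neighborhood $F\times D^2$. After changing the trivialization by a map $F\to S^1$, the pushoff map $\pi_1(F)\to\pi_1(CH\setminus F)$ is trivial. The trivialization induces on $\partial F$ the framing for which $F\cdot F=0$. This is the framing of the Casson handle, because $H_2(CH)=0$.

The attaching circles of the caps of $H(F)$ lie in $F\times S^1$, and now bound generically immersed disks in the exterior of $F$. Blow up each point at which two different disks meet, making the disks disjoint. Each disk has a normal Euler number relative to the framing of its cap. If this number is odd, blow up one more point on the disk. Finally, add local kinks, each of which changes the Euler number by $\pm2$, until every disk has Euler number zero and at least one double point. The union of $F\times D^2$ with neighborhoods of these disks is a plumbed handle.
\end{proof}

\subsection{The construction}\label{subsec:construction}

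Embed $N$ in the K3 surface as in Theorem~\ref{thm:gompf}. Blow up a point outside $N$, and let $Z$ be the complement of $\inter N$. Since $\eta$ is nullhomotopic in $Z$, the map $\pi_1(\partial N)\to\pi_1(Z)$ is trivial. As the K3 surface is simply connected, van Kampen's theorem shows that $Z$ is simply connected.

Let $\beta\in H_2(\partial N)$ be dual to $\eta$. In $Z$ it has square zero and meets any disk bounded by $\eta$ algebraically once. Measure the self-intersection of such a disk using the $0$-framing. Adding the exceptional class changes its parity, and adding $\pm\beta$ changes it by $\pm2$. So $\eta$ bounds an immersed disk $d$ in $Z$ with $d\cdot d=0$. By Casson's theorem, $Z$ contains a Casson handle attached along $\eta$ with the $0$-framing.

By Freedman's theorem, this Casson handle contains a topological 2-handle $h_{\mathrm{top}}$ attached along $\eta$ with the $0$-framing. Being compact, $h_{\mathrm{top}}$ lies in a finite subtower $T$. Apply Lemma~\ref{lem:plumbed} to the Casson handle attached to each tip of $T$. We obtain a compact submanifold
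\[
V=N\cup T\cup(\text{one plumbed handle on each tip of }T)
\]
of a blowup $S=K3\,\#\,k\CPb$. All of the blowups take place outside $N$. The manifold $V$ is built from handles of index at most two.

If we undo the self-plumbings of the caps, but not those within $T$, we get an abstract manifold
\[
B=N\cup T\cup\bigcup\nolimits_j H(F_j).
\]
By Lemma~\ref{lem:caps}, each $H(F_j)$ is a standard 2-handle, and hence so is their union with $T$. By Lemma~\ref{lem:ball}, $B$ is a 4-ball. Thus $V$ is obtained from a 4-ball by identifying finitely many disjoint \emph{plumbing regions} $D^2\times D^2$ in pairs. The two regions in each pair are neighborhoods of parallel cocores of the same cap. In particular, $V$ is homotopy equivalent to a wedge of circles.

Next we add a surface. Resolving the intersection point of a fiber and a section of the K3 surface gives a torus of square zero that meets $\phi$ once. Tube together two parallel, coherently oriented copies of it. The result is a genus two surface $\Sigma$ with
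\[
\Sigma\cdot\Sigma=0,\qquad\Sigma\cdot\phi=2.
\]
We may assume that $\Sigma$ misses the points that were blown up, so it lies in $S$ and is orthogonal to the exceptional classes. Put $\Sigma$ in general position with respect to the cores of the handles of $V$. After an isotopy, $\Sigma\cap V$ is a union of disjoint, properly embedded disks $\Delta_1,\dots,\Delta_r$. We may assume that $r\geq1$, by pushing a small disk of $\Sigma$ into $V$ if necessary.

Let $\Sigma^\circ$ be the complement in $\Sigma$ of the interiors of these disks. Choose a tubular neighborhood $\Sigma\times D^2$ that meets $V$ in $\bigcup_i\Delta_i\times D^2$, and set
\[
X=V\cup(\Sigma\times D^2)=V\cup(\Sigma^\circ\times D^2)\subset S.
\]
Replacing $N$ by $N_n$ gives $V_n\subset X_n\subset S_n$, with $X_0=X$. Let $Y=\partial X$.

\begin{proof}[Proof of Proposition~\ref{prop:input}]
For (a), note that $X$ is obtained from $V$ by adding 1- and 2-handles. It deformation retracts to $V\cup\Sigma$, and $V\cap\Sigma$ consists of $r$ disks. So $X$ is homotopy equivalent to the wedge of $V$, $\Sigma$ and $r-1$ circles. Since $\Sigma\cdot\Sigma=0$ and $H_1(X)$ is free, the map $H_2(X)\to H_2(X,Y)$ vanishes. We take $\alpha\in H_2(Y)$ to be a class mapping to $[\Sigma]$.

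By Lemma~\ref{lem:ball}, $N\cup h_{\mathrm{top}}$ and $N_n\cup h_{\mathrm{top}}$ are topological 4-balls, and they have the same boundary. The Alexander trick gives a homeomorphism between them that is the identity on the boundary. Extending by the identity, we obtain homeomorphisms $V\to V_n$ and $X\to X_n$ relative to the boundary.

For (b), we first treat $V$. Its universal cover $\widetilde V$ is a locally finite union of copies of $B$, indexed by the vertices of a tree. Adjacent copies overlap in one plumbing region. We claim that the union over any finite subtree is a 4-ball.

By induction, it is enough to consider $U\cup B'$, where $U$ is the union over a smaller subtree and $B'$ is a copy of $B$ meeting $U$ in a single plumbing region $P$. Let $C$ be the closure of $B'\setminus P$. Then $U\cup B'$ is obtained by attaching $C$ to $\partial U$ along the solid torus $C\cap P$. Since $P$ is a neighborhood of a cocore of a cap, $C$ is diffeomorphic to $B$ with that cap omitted, and $C\cap P$ corresponds to the attaching region of the cap. By Lemmas~\ref{lem:caps} and~\ref{lem:ball}, $C$ is a 4-ball with one 1-handle, and the core of $C\cap P$ runs once over the 1-handle. By the light bulb trick, this core is isotopic to $S^1\times\{\mathrm{pt}\}$ in $\partial C=S^1\times S^2$. Hence $C$ is a collar $(C\cap P)\times[0,1]$, and $U\cup B'\cong U$. This proves the claim, so every compact subset of $\widetilde V$ lies in a 4-ball.

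By the wedge decomposition in (a), $\widetilde X$ is a union of copies of $\widetilde V$ and of $\widetilde\Sigma\times D^2$, again arranged in a tree. Adjacent copies overlap in a single lift of some $\Delta_i\times D^2$. A given compact set lies in the union over a finite subtree. In each plane $\widetilde\Sigma$ of this subtree, choose a large disk whose boundary misses the lifts of the $\Delta_i$. Delete the interiors of the lifts that it contains, leaving a disk with holes $\Pi$. Enlarge the subtree by the copies of $\widetilde V$ adjacent to these holes. In each copy of $\widetilde V$ in the subtree, choose a 4-ball containing a neighborhood of the relevant part of the compact set and of the solid tori along which the pieces $\Pi\times D^2$ are attached.

The union of these balls and the pieces $\Pi\times D^2$ contains the compact set. Each $\Pi$ consists of collars of its inner boundary circles joined by a tree of bands. So the union consists of 4-balls joined by a tree of 1-handles, and it is a 4-ball.

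For (c), define a double cover $\widehat V\to V$ from two copies $B^0$ and $B^1$ of $B$. Whenever two plumbing regions $P,P'\subset B$ are identified in $V$, we identify $P\subset B^0$ with $P'\subset B^1$, and $P\subset B^1$ with $P'\subset B^0$. This cover is connected. It extends to a double cover $\widehat X\to X$, because $\pi_1(V)$ is a free factor of $\pi_1(X)$.

Both $B^0$ and $B^1$ are embedded in $\widehat V$, and they overlap only where a cap of $B^0$ meets the \emph{same} cap of $B^1$. Omit all the $v$-caps from $B^0$ and all the $u$-caps from $B^1$. The two resulting submanifolds of $\widehat V$ are disjoint. By Lemma~\ref{lem:caps}, each contains standard 2-handles on all the tips of its copy of $T$. Hence each contains a standard 2-handle attached to its copy of $N$ along $\eta$ with the $0$-framing. So the two lifts of $N$ lie in disjoint copies of the ball $N\cup h$. The manifold $\widehat X_n$ is obtained from $\widehat X$ by replacing both lifts of $N$ by $N_n$. Applying Lemma~\ref{lem:ball} in the two balls gives a diffeomorphism $\widehat X\to\widehat X_n$ that is the identity near the boundary.

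For (d), recall that $\pi_1(V)$ is free, and that $\pi_1(\partial V)$ maps onto it because $V$ has no handles of index above two. Choose a framed link in $\partial V$ that represents a free basis and misses the solid tori $\partial\Delta_i\times D^2$. Attaching 2-handles to $V_n$ along this link gives a contractible manifold $A_n$, whose boundary does not depend on $n$. So $A_n\cup-A_0$ is a homotopy 4-sphere containing $V_n$.

In $A_0$, join the oriented disks $\Delta_i$ by $r-1$ tubes and add two more tubes, all compatible with the orientations. This gives a properly embedded copy of $\Sigma^\circ$ with the same boundary. It is homologous to the union of the disks, so the framings of the circles $\partial\Delta_i$ extend over its normal bundle. The union of $V_n$ with a tubular neighborhood of this surface in $-A_0$ is a copy of $X_n$.

For (e), we use $X_n\subset S_n=K3_n\,\#\,k\CPb$. Let $K$ be the sum of $2\phi$ and the exceptional classes. By \eqref{eq:k3} and the blowup formula, $\SW_{S_n}(K)=\pm n$. Also $K\cdot\alpha=2\phi\cdot\Sigma=4$.

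For (f), replace $X_n\subset M$ by $X_0$ to obtain a manifold $M'$. By (a) it is homeomorphic to $M$, and we write $K$ also for the corresponding class in $M'$. The manifold $M$ is obtained from $M'$ by $1/n$-surgery on $\Lambda$. Both $\Lambda$ and the core torus of the surgery are nullhomologous, since $H_2(N)=H_2(N_n)=0$. In this situation the surgery formula of Morgan, Mrowka and Szab\'o \cite{MMS} (see also \cite{FPS}) reads
\[
\SW_M(K)=\SW_{M'}(K)+n\sum_{\mathfrak s}\SW_{M''}(\mathfrak s),
\]
for suitable choices of signs. Here $M''$ is the $0$-surgery on $\Lambda$, and the sum runs over its spin$^c$ structures that agree with $K$ away from the torus. Now $M'$ contains the genus two surface $\Sigma$, which has square zero and represents $\alpha$. By the adjunction inequality \cite{KM}, every basic class of $M'$ pairs with $\Sigma$ to at most $2$ in absolute value. As $K\cdot\Sigma=4$, we get $\SW_{M'}(K)=0$. Hence $\SW_M(K)\in n\Z$.
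\end{proof}

\section{The reflection group trick}\label{sec:reflection}

\subsection{The closed manifolds}

We use the construction of \cite{Dav}, in the form reviewed in \cite[\S3]{DHHRS}. By \cite[Proposition 2.13]{PS}, $Y$ has a triangulation $\T$ that is \emph{flag-no-square}: it is a flag complex, and each cycle of length four has a diagonal. Let $W$ be the right-angled Coxeter group with one generator for each vertex of $\T$, in which two generators commute when their vertices are adjacent.

For a compact 4-manifold $X$ with boundary $Y$, let $D(X)$ be the quotient of $W\times X$ in which $(w,x)$ is identified with $(wv,x)$ whenever $x$ lies in the cell of $Y$ dual to the vertex $v$. This is a smooth manifold with a smooth proper action of $W$. The images of the sets $\{w\}\times X$ are its \emph{chambers}. The commutator subgroup $W_0$ of $W$ is torsion-free, has finite index, and preserves orientation. So $Q(X)=D(X)/W_0$ is a closed oriented 4-manifold. Projection to the second factor defines a \emph{folding map} $Q(X)\to X$, which is a retraction onto a chamber.

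\begin{lemma}[{\cite{Dav}; see \cite[Lemmas 3.1 and 3.2]{DHHRS}}]\label{lem:exhaust}
The manifold $D(X)$ is exhausted by compact submanifolds $X=P_1\subset P_2\subset\cdots$, where $P_{j+1}$ is obtained by attaching one chamber to $P_j$ along a PL 3-ball in the boundary. In particular, $P_j$ is PL homeomorphic to a boundary sum
\[
X\,\natural\,(\pm X)\,\natural\cdots\natural\,(\pm X),
\]
with the homology of each chamber corresponding to that of a summand.
\end{lemma}

By van Kampen's theorem, each $P_j$ is $\pi_1$-injective in $D(X)$. Since PL homeomorphic smooth 4-manifolds are diffeomorphic, we may identify $\inter P_j$ smoothly with the interior of the boundary sum.

Set $Q_n=Q(X_n)$, using the same triangulation for all $n$. Applying the homeomorphism of Proposition~\ref{prop:input}(a) in each chamber gives a $W$-equivariant homeomorphism $D(X_0)\to D(X_n)$. It descends to a homeomorphism
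\[
f_n\colon Q_0\to Q_n.
\]

\subsection{The double and universal covers}

Let $\widehat Q_n\to Q_n$ be the pullback of $\widehat X_n\to X_n$ under the folding map. It is a connected double cover, assembled from copies of $\widehat X_n$. The map $f_n$ lifts to a homeomorphism $\widehat f_n\colon\widehat Q_0\to\widehat Q_n$ that is the identity on the boundaries of these copies.

\begin{proposition}\label{prop:double}
There is a diffeomorphism $\widehat Q_0\to\widehat Q_n$ that induces the same isomorphism of fundamental groups as $\widehat f_n$.
\end{proposition}

\begin{proof}
Apply the diffeomorphism of Proposition~\ref{prop:input}(c), taken to be the identity near the boundary, in each copy of $\widehat X_0$. The resulting diffeomorphism agrees with $\widehat f_n$ on the union of the boundaries of the copies. By Proposition~\ref{prop:input}(a), $\widehat Q_0$ is obtained from this union, up to homotopy, by attaching cells of dimension at least two. So the union is connected and carries $\pi_1(\widehat Q_0)$.
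\end{proof}

\begin{proposition}\label{prop:R4}
The universal cover of $Q_n$ is diffeomorphic to $\R^4$. In particular, $Q_n$ is aspherical.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:double}, we may take $n=0$. Let $L$ be a compact, connected subset of the universal cover $\widetilde Q_0$. Its image in $D(X_0)$ lies in some $\inter P_j$. So $L$ lies in a component of the preimage of $\inter P_j$, and by $\pi_1$-injectivity this component is the universal cover of $\inter P_j$.

The universal cover of a boundary sum of copies of $\pm X_0$ consists of copies of $\pm\widetilde X_0$, glued along 3-balls in their boundaries in the pattern of a tree. By Proposition~\ref{prop:input}(b), any compact subset of it lies in a finite boundary sum of 4-balls, which is a 4-ball. Apply this to a compact neighborhood of $L$ and shrink the ball slightly. We find that $L$ lies in the interior of a smooth closed 4-ball in $\widetilde Q_0$.

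Thus $\widetilde Q_0$ is the union of a sequence of smooth 4-balls, each contained in the interior of the next. By the disk theorem, the region between two consecutive balls is diffeomorphic to $S^3\times[0,1]$. So $\widetilde Q_0$ is a 4-ball with an open collar attached, and is diffeomorphic to $\R^4$.
\end{proof}

\section{Exotic homeomorphisms}\label{sec:exotic}

The double and universal covers cannot distinguish the manifolds $Q_n$. We use instead the covers $D(X_n)$, in which the chambers are not unwrapped.

\begin{theorem}\label{thm:marked}
If $m\neq n$, then the homeomorphism $f_m\circ f_n^{-1}\colon Q_n\to Q_m$ is not homotopic to a diffeomorphism.
\end{theorem}

\begin{proof}
Suppose that it is. The map $f_m\circ f_n^{-1}$ lifts to a homeomorphism $D(X_n)\to D(X_m)$ that takes the first chamber to the first chamber and is the identity on its boundary $Y$. Lifting the homotopy, we obtain a diffeomorphism $D(X_n)\to D(X_m)$ with the same effect on homology. Its restriction to the first chamber is a smooth embedding $X_n\to D(X_m)$ that takes $\alpha$ to the class $\alpha$ of the first chamber. The image is compact, so Lemma~\ref{lem:exhaust} gives a smooth embedding
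\[
X_n\longrightarrow X_m\,\natural\,(\pm X_m)\,\natural\cdots\natural\,(\pm X_m)
\]
taking $\alpha$ to the class $\alpha$ of the first summand.

Embed the first summand in $S_m$, and embed each of the others in a homotopy 4-sphere using Proposition~\ref{prop:input}(d). The boundary sum then embeds in $M=S_m\,\#\,\Theta$, where $\Theta$ is a homotopy 4-sphere. Summing with a homotopy sphere does not change Seiberg--Witten invariants \cite{KMT}. So by Proposition~\ref{prop:input}(e), $M$ has a class $K$ with $K\cdot\alpha=4$ and $\SW_M(K)=\pm m$. Since $M$ contains $X_n$, Proposition~\ref{prop:input}(f) gives $m\in n\Z$.

The inverse diffeomorphism shows in the same way that $n\in m\Z$. As $m$ and $n$ are nonnegative, they are equal.
\end{proof}

\section{Automorphisms of the fundamental group}\label{sec:aut}

Let $\Gamma=\pi_1(Q_0)$. To pass from Theorem~\ref{thm:marked} to a statement about diffeomorphism types, we show that $Q_0$ has only finitely many homotopy classes of self-homotopy equivalences. This is where we use the no-square condition, and it is the reason that $\Sigma$ was given genus two.

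\subsection{Hyperbolicity}

\begin{lemma}\label{lem:hyperbolic}
The group $\Gamma$ is word hyperbolic.
\end{lemma}

\begin{proof}
Let $G=\pi_1(X_0)$. It is the free product of a genus two surface group and a finitely generated free group, so it is hyperbolic. Lift $\T$ to a triangulation $\widetilde\T$ of $\partial\widetilde X_0$, and let $\widetilde W$ be the associated right-angled Coxeter group, which is infinitely generated. The group $G$ permutes the generators of $\widetilde W$ freely, and $\Gamma$ has finite index in $\widetilde W\rtimes G$ \cite[\S11.1]{DavBook}. It is enough to show that this semidirect product is hyperbolic.

Let $\mathcal C$ be the cubical Davis complex of $\widetilde W$. It is simply connected, its 1-skeleton $\mathcal G$ is the Cayley graph of $\widetilde W$, and each vertex link is $\widetilde\T$. The group $\widetilde W\rtimes G$ acts on $\mathcal G$ with one orbit of vertices, whose stabilizers are the conjugates of $G$. There are finitely many orbits of edges, and edge stabilizers have order two.

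We first check that $\mathcal G$ is hyperbolic. Give each cube of $\mathcal C$ the metric of a regular hyperbolic cube with small side length. Because $\T$ is a finite flag-no-square complex, the corresponding piecewise spherical metric on $\T$ is CAT(1) when the side length is small enough; see \cite[\S4.2]{Gro} or \cite[Appendix I]{DavBook}. Its covering space $\widetilde\T$ is then CAT(1) as well, since it is locally CAT(1) and has no closed geodesic of length less than $2\pi$. Hence $\mathcal C$ is CAT($-1$). It has finitely many isometry types of cells, so it is quasi-isometric to $\mathcal G$ \cite[Chapter I.7]{BH}.

Next we check that $\mathcal G$ is \emph{fine}, meaning that each edge lies in only finitely many embedded cycles of any given length $\ell$. In a right-angled Coxeter group, a word of length $\ell$ representing the identity can be reduced to the empty word by cancellations and at most $\ell^2$ commutations. So such a cycle bounds a van Kampen diagram with at most $\ell^2$ squares. The diagram is a disk because the cycle is embedded. Thus each of its squares is joined to the given edge by a chain of at most $\ell^2$ squares, with consecutive squares sharing an edge. Since $\widetilde\T$ is locally finite, each edge of $\mathcal C$ lies in only finitely many squares. There are therefore only finitely many such cycles.

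An action of this kind on a fine hyperbolic graph is Bowditch's definition \cite{Bow} of $\widetilde W\rtimes G$ being hyperbolic relative to $G$. A finitely generated group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Osi}.
\end{proof}

The following consequence is standard.

\begin{lemma}\label{lem:out}
The group $\Out(\Gamma)$ is finite.
\end{lemma}

\begin{proof}
A torsion-free hyperbolic group with infinite outer automorphism group splits nontrivially over a trivial or infinite cyclic subgroup \cite{Pau}, \cite[Corollary 1.3]{BF}. Suppose that $\Gamma$ has such a splitting. The vertex groups have infinite index, so they are fundamental groups of noncompact aspherical 4-manifolds and have $H_4=0$. The edge group has $H_3=0$. The Mayer--Vietoris sequence then gives $H_4(\Gamma)=0$. This is impossible, since $Q_0$ is closed, oriented and aspherical.
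\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifolds $Q_n$ are homeomorphic. They satisfy (a), (b) and (c) by Proposition~\ref{prop:R4}, Proposition~\ref{prop:double} and Lemma~\ref{lem:hyperbolic}. It remains to show that they represent infinitely many diffeomorphism types.

Fix $m$. For each $n$ such that $Q_n$ is diffeomorphic to $Q_m$, choose a diffeomorphism $g_n\colon Q_n\to Q_m$. The self-homeomorphism $f_m^{-1}\circ g_n\circ f_n$ of $Q_0$ determines an element of $\Out(\Gamma)$. Suppose that $n$ and $n'$ determine the same element. Since $Q_0$ is aspherical, the two self-homeomorphisms are homotopic. Then the diffeomorphism $g_{n'}^{-1}\circ g_n$ is homotopic to $f_{n'}\circ f_n^{-1}$, and Theorem~\ref{thm:marked} gives $n=n'$. So each diffeomorphism type occurs at most $|\Out(\Gamma)|$ times among the $Q_n$. By Lemma~\ref{lem:out}, an infinite subfamily is pairwise nondiffeomorphic.
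\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions}]
Let $\Gamma$ act on the universal cover $\widetilde Q_n$ by deck transformations, through the isomorphism induced by $f_n$. Lifts of the $f_n$ show that these actions are topologically conjugate. Let $\Gamma'=\pi_1(\widehat Q_0)$, a subgroup of index two. The diffeomorphism of Proposition~\ref{prop:double} lifts to a $\Gamma'$-equivariant diffeomorphism $\widetilde Q_0\to\widetilde Q_n$. Use it to transport the action of $\Gamma$ on $\widetilde Q_n$ to $\widetilde Q_0\cong\R^4$. The resulting actions all coincide on $\Gamma'$. Their quotients are the manifolds $Q_n$, infinitely many of which are pairwise nondiffeomorphic.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:marked} is unchanged if we take connected sums of $Q_n$ and $Q_m$ with arbitrary homotopy 4-spheres, since the additional summands can be absorbed into $\Theta$. So the $Q_n$ represent infinitely many classes even modulo connected sum with homotopy spheres.
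\end{remark}

\end{document}
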